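\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stable failure of soliton resolution]
{Stable failure of soliton resolution for the nonlinear Schr\"odinger
equation with combined power-type nonlinearities}
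\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the soliton resolution conjecture for radial solutions of the
nonlinear Schr\"odinger equation is false in two dimensions, even for generic
data and generic nonlinearities. For an open set of mass-supercritical combined
power-type nonlinearities, and for an open set of localized radial data, the
solution converges locally to a stable soliton while a fixed amount of mass
remains at distance $t^{1/4}$ from it, up to logarithms. This mass is neither a
soliton nor radiation.

The mass is carried by an internal mode. The radiation emitted by the mode
drives the soliton towards a frequency at which the mode dissolves into the
continuous spectrum. In two dimensions this frequency is approached so slowly
that the mode spreads indefinitely without ever being released.
\end{abstract}

\maketitle
\tableofcontents

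\section{Introduction}

This paper concerns the long-time behaviour of solutions to
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=\sum_{j=1}^J\lambda_j|u|^{p_j}u\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $x\in\R^2$, the $\lambda_j$ are real, $2<p_1<\dots<p_J$, and
$\lambda_J>0$. All the powers are mass-supercritical and energy-subcritical.
The flow conserves the mass $\|u\|_2^2$ and the energy
\[
E(u):=\int_{\R^2}\Bigl[\tfrac12|\nabla u|^2
+\sum_j\tfrac{\lambda_j}{p_j+2}|u|^{p_j+2}\Bigr]dx .
\]
As the highest power is defocusing, every $H^1$ solution is global and bounded
in $H^1$; see \cite{Caz}.

Tao, Visan, and Zhang \cite{TVZ} studied this equation with two powers in
dimensions $n\ge3$. For $\lambda_2>0$ they proved global well-posedness. For
$p_1>4/n$ they also proved scattering, provided that $\lambda_1>0$ or that the
mass is small. The asymptotic behaviour for competing signs and large mass was
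left open. Here there are solitons, and the expected answer is the \emph{soliton
resolution conjecture} \cite{Sof,Tao}: a generic solution should satisfy
\begin{equation}\label{src}
u(t)=(\text{finitely many solitons})+e^{it\Delta}u_++o_{H^1}(1)
\quad\text{as }t\to\infty .
\end{equation}
The word `generic' allows for exceptions such as the breathers of the integrable
cubic equation; see \cite{Ger}. The radial case is singled out in \cite{Tao} as
the basic one.

There is substantial evidence for \eqref{src}. For $n\ge5$, Tao \cite{Tao}
proved it with the solitons replaced by elements of a compact attractor. Near a
stable ground state it is known for $n\ge3$, and for symmetric data in the plane
\cite{CT}; see the survey \cite{CM}. These local results assume that the
linearized operator has no resonance at the edge of its continuous spectrum.
Along a branch of solitons this typically fails only at isolated frequencies.
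Our main result shows that in two dimensions such a frequency can attract an
open set of solutions, all of which violate \eqref{src}.

We take data in
\[
\Sigma^2:=\{\phi\in H^2(\R^2);\ \phi\text{ is radial and }|x|^2\phi\in L^2\},
\]
and we write
$\Omega(t):=\{x;\ (\log t)^{-4}\le|x|\,t^{-1/4}\le(\log t)^4\}$.

\begin{theorem}[Stable failure of soliton resolution]\label{main}
There are even integers $2<p_1<\dots<p_J$ and a nonempty open set of
coefficients $(\lambda_1,\dots,\lambda_J)$, with $\lambda_J>0$, for which the
following holds. Equation \eqref{nls} has a soliton with profile $Q$ that is
orbitally stable among radial solutions. Every $H^1$-neighbourhood of $Q$
contains a nonempty open subset $\mathcal O$ of $\Sigma^2$ such that, for some
$m>0$ and all $u_0\in\mathcal O$,
\begin{gather}
\lim_{t\to\infty}\ \inf_{\gamma\in\R}\|u(t)-e^{i\gamma}Q\|_q=0
\quad\text{for all }2<q<\infty,\label{local}\\
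\liminf_{t\to\infty}\int_{\Omega(t)}|u(t,x)|^2\,dx\ge\frac m2 .\label{cloud}
\end{gather}
\end{theorem}

We call the part of the solution detected by \eqref{cloud} the \emph{cloud}. It
spreads, so it is not a soliton, but it spreads too slowly to be a free wave.
This also rules out the analogue of Tao's theorem in the plane.

\begin{corollary}\label{cor}
Let $u_0\in\mathcal O$. There is no decomposition
\[
u(t)=\sum_{k=1}^{k_0}w_k(t,\cdot-x_k(t))+e^{it\Delta}u_++o_{L^2}(1)
\]
with $u_+\in L^2$, $k_0<\infty$, and the $w_k(t)$ ranging over a compact subset
of $L^2$.
\end{corollary}

The closest earlier examples that we know of have a prescribed time-dependent
potential. Yafaev \cite{Yaf1,Yaf2} discovered that a bound state which
disappears slowly enough destroys asymptotic completeness, and Soffer and Wu
\cite{SW} constructed stable self-similar solutions in a related setting. The
large-data decomposition of Liu and Soffer \cite{LS} leaves room for spreading
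parts of this kind. In Theorem~\ref{main} the equation is autonomous and
translation invariant, and the solution itself produces the slow variation. For
the energy-critical wave equation, Chen, Holmer, and Shen \cite{CHS} recently
disproved a fixed-profile form of the conjecture by constructing a solution with
specially prepared radiation. No such preparation is needed here.

We derive Theorem~\ref{main} from a general criterion. Write the equation as
\begin{equation}\label{gnls}
iu_t+\Delta u+f(u)=0,\qquad f(u):=g(|u|^2)u .
\end{equation}
Assumption~\ref{ass} below asks for a branch of stable solitons $Q_\omega$ whose
only radial internal mode is absorbed by the continuous spectrum as $\omega$
increases to $1$, together with the usual Fermi golden rule condition.

\begin{theorem}[Criterion]\label{criterion}
Under Assumption~\ref{ass}, the conclusions of Theorem~\ref{main} hold for
\eqref{gnls} with $Q=Q_1$.
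\end{theorem}

The proof occupies Sections~3 and~4. The following heuristic explains it. For
$\omega<1$ the internal mode decays like $e^{-\kappa|x|}$. Binding in two
dimensions is exponentially weak \cite{Sim}, so that
$L:=\log(1/\kappa)\sim(1-\omega)^{-1}$. A mode of mass $m$ has amplitude
$|a|\sim\sqrt m\,\kappa L$ on the soliton. By the radiation damping mechanism of
Sigal \cite{Sig}, Buslaev and Perelman \cite{BP}, and Soffer and Weinstein
\cite{SoW}, it emits a second harmonic, and $\dot\omega\sim|a|^4$. Hence
\[
\dot\kappa\sim-m^2L^6\kappa^5,\qquad \kappa\sim(t\log^6t)^{-1/4}.
\]
Thus $\kappa$ changes very little over the natural time scale $\kappa^{-2}$ of
the mode, and the mode is never released. The mass that it loses is comparable
to the total change of $\omega$, which can be made much smaller than $m$.

To make this rigorous we do not use dispersive estimates for the linearized
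flow, which degenerate as $\omega\to1$. Instead we decompose the solution in the
frequency $\tau$ dual to \emph{time}. Away from $\tau=0$ and $\tau=-\kappa^2$
the linearized equation can be inverted, almost locally in time. Near these two
frequencies, conservation of mass alone gives sufficient bounds. The motion of
$\omega$ is then read off from the energy flux. Table~\ref{tab} lists the main
pieces.

\begin{table}[h]
\begin{tabular}{|l|c|c|c|}
\hline
Piece & Frequency & Local size at most & $L^2$-norm\\ \hline
cloud & $\tau\sim-\kappa^2$ & $t^{-1/4}$ & close to $\sqrt m$\\ \hline
slow radiation & $-\kappa^2\ll\tau\le1/4$ & $t^{-3/8}$ & $\ll\sqrt m$\\ \hline
second harmonic & $\tau\approx\omega$ & $t^{-1/2}$ & $\ll\sqrt m$\\ \hline
\end{tabular}
\caption{The main pieces of $u-e^{i\gamma}Q_\omega$, ignoring small powers of
$t$.}\label{tab}
\end{table}

In Section~5 we verify the hypothesis of the criterion, without numerical input.

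\begin{theorem}[A resonant nonlinearity]\label{example}
Assumption~\ref{ass} holds for some $g\in C_c^\infty((0,\infty))$.
\end{theorem}

The assumption is stable under perturbations of $g$ (Lemma~\ref{open}), so
polynomial approximation yields Theorem~\ref{main}. This is done in Section~6.

\begin{remark}
The number of powers in Theorem~\ref{main} is not explicit, and we do not know
whether two suffice. The set $\mathcal O$ is open in $\Sigma^2$; we make no
claim about nonradial perturbations or about openness in $H^1$. The mechanism is
specific to the plane. By \eqref{local}, it does not contradict versions of the
conjecture in which the error is measured in $L^q$ with $q>2$.
\end{remark}

\section{Preliminaries}

All functions of $x$ are radial, and $r:=|x|$. Implicit constants may depend on
$g$. We write $\la\phi,\phi'\ra:=\Re\int\phi\bar\phi'\,dx$ and
$\la t\ra:=(1+t^2)^{1/2}$. The modified Bessel functions are $K_j$ and $I_0$,
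and $H_0$ is the Hankel function of the first kind. We often use the radial
Sobolev inequality
\begin{equation}\label{radial}
|\phi(x)|\lesssim r^{-1/2}\|\phi\|_{H^1}.
\end{equation}
We always suppose that $g(s)/s^{100}$ is real and smooth on $[0,\infty)$, with
derivatives of polynomial growth. The exponent $100$ has not been optimized.

Let $\sigma:=\la x\ra^{-20}$. We use the local norms
\[
\|\phi\|_{X}:=\|\sigma\phi\|_{H^2},\qquad
\|\phi\|_{X^1}:=\|\sigma\phi\|_{H^1},\qquad
\|\phi\|_{X'}:=\|\sigma^2\phi\|_{H^2}.
\]
Source terms are measured by $\|W\|_Y:=\|\sigma^{-1}W\|_{H^1}$ if $W$ is a
scalar, and by $\|W\|_Y:=\|\sigma^{-1}W_1\|_{H^1}+\|\sigma W_2\|_{H^1}$ if
$W=(W_1,W_2)$. For a function of time with values in a Hilbert space $B$, we set
$\|F\|_{B,t}:=\|F\|_{L^2([t-1,t];B)}$. The dispersive inequality and the
commutation of $x+2it\nabla$ with the free flow give
\begin{equation}\label{disp}
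\|e^{it\Delta}\phi\|_X\lesssim\la t\ra^{-1}\|\phi\|_{\Sigma^2}.
\end{equation}

A soliton profile is a positive, exponentially decaying solution of
$-\Delta Q+\omega Q=f(Q)$. Given one, we set
\begin{gather*}
V_2:=g'(Q^2)Q^2,\quad V_1:=g(Q^2)+V_2,\quad
V:=\begin{pmatrix}V_1&V_2\\V_2&V_1\end{pmatrix},\\
L_\pm:=-\Delta+\omega-V_1\mp V_2,\qquad
\A(\tau):=\diag(-\Delta-\tau,\,-\Delta+\tau+2\omega)-V .
\end{gather*}
With $\phi_\pm:=\Phi_1\pm\Phi_2$ and $\lambda:=\tau+\omega$, the equation
$\A(\tau)\Phi=0$ reads
\begin{equation}\label{pm}
L_+\phi_+=\lambda\phi_-,\qquad L_-\phi_-=\lambda\phi_+ .
\end{equation}
The edge of the continuous spectrum is at $\tau=0$. We put $e:=(1,0)$, and we
let $N_2(\eps)$ be the quadratic term in the Taylor expansion of $f(Q+\eps)$.

\begin{assumption}\label{ass}
There is a soliton profile $Q$ with $\omega=1$ such that, on radial functions:
\begin{itemize}
\item[(A1)] $\la L_+\phi,\phi\ra\gtrsim\|\phi\|_2^2$ for all real $\phi\perp Q$.
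\item[(A2)] $\A(\tau)$ has no kernel in $L^2$ for real $\tau\ne-1$.
\item[(A3)] $\A(0)\psi=0$ has a real solution with $\psi\to e$ as $r\to\infty$,
and
\[
\int(\partial_\omega V)\psi\cdot\psi\,dx<2\int\psi_2^2\,dx .
\]
\item[(A4)] The equation $\A(1)\phi=\N$ has no exponentially decaying solution.
Here $\N_1$ and $\N_2$ are the coefficients of $e^{-2i\vartheta}$ and
$e^{2i\vartheta}$ in $N_2(e^{-i\vartheta}\psi_1+e^{i\vartheta}\psi_2)$.
\end{itemize}
\end{assumption}

We recall the standard consequences of (A1); see \cite{Wei,GSS}. As
$L_+Q'=-Q'/r^2$, the operator $L_+$ has a negative direction. By (A1) it has
only one and is invertible. Thus $Q$ lies on a smooth branch $Q_\omega$, which
gives meaning to $\partial_\omega V$. The function
$\Lambda:=\partial_\omega Q_\omega=-L_+^{-1}Q_\omega$ obeys
$\la\Lambda,Q_\omega\ra>0$, and
\begin{equation}\label{dE}
\tfrac{d}{d\omega}E(Q_\omega)=-\omega\la\Lambda,Q_\omega\ra<0 .
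\end{equation}
The linearized energy $\la L_+\Re\eps,\Re\eps\ra+\la L_-\Im\eps,\Im\eps\ra$ is
coercive in $H^1$ under the conditions
\begin{equation}\label{orth}
\la\eps,Q_\omega\ra=\la\eps,i\Lambda\ra=0 .
\end{equation}
Finally, $Q$ is orbitally stable. A solution that starts close enough to $Q$ in
$H^1$ is global and can be written as
$u=e^{i\gamma(t)}(Q_{\omega(t)}+\eps(t))$, where \eqref{orth} holds and
$\|\eps\|_{H^1}+|\omega-1|$ stays as small as we please.

\begin{lemma}[Modulation]\label{mod}
In this decomposition,
\begin{equation}\label{eps eq}
i\eps_t+\Delta\eps-\dot\gamma\eps+V_1\eps+V_2\bar\eps=-G,
\end{equation}
where
\begin{gather*}
|\dot\omega|+|\dot\gamma-\omega|+\|G\|_2\lesssim\|\eps\|_{X^1}^2,\qquad
\|G\|_Y\lesssim\|\eps\|_{X^1}\|\eps\|_X,\\
\|G-G_2(\eps,\eps)\|_Y\lesssim\|\eps\|_{X^1}^2\|\eps\|_X .
\end{gather*}
Here $G_2(\eps,\eps)=N_2(\eps)+c_1(\eps)Q_\omega+ic_2(\eps)\Lambda$ for certain
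real quadratic forms $c_1,c_2$. The symmetric real-bilinear map $G_2$ has
exponentially decaying coefficients and is bounded from $X^1\times X'$ to $Y$.
\end{lemma}

\begin{proof}
Substitution gives \eqref{eps eq} with
$G=N-(\dot\gamma-\omega)Q_\omega+i\dot\omega\Lambda$, where $N$ is the part of
$f(Q_\omega+\eps)$ of order at least two in $\eps$. Differentiate \eqref{orth}.
The linear terms drop out because $L_-Q_\omega=0$ and $L_+\Lambda=-Q_\omega$.
What remains is a system for $(\dot\omega,\dot\gamma-\omega)$ whose matrix is
within $O(\|\eps\|_{X^1})$ of an invertible one, and whose right-hand side
consists of $\la N,iQ_\omega\ra$ and $\la N,\Lambda\ra$.

By \eqref{radial}, the derivatives of $f$ that occur in Taylor's formula are
$O(\sigma^4)$ for $r\ge1$, which supplies all the weights. The claims now follow
from $H^1\subset L^q$ for $2\le q<\infty$ and from $H^1\cdot H^2\subset H^1$.
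\end{proof}

We also need Fourier multipliers in time. Let $D:=i\partial_t$, so that $q(D)$
multiplies $e^{-i\tau t}$ by $q(\tau)$. We fix an even function
$\chi\in C_c^\infty((-2,2))$ that equals one on $[-1,1]$. We write $P_\mu$ both
for the symbol $\chi(\tau/\mu)$ and for the corresponding operator.

\begin{lemma}[Multipliers]\label{mult}
Let $0<\mu\le1$, and let $q(\tau):B\to B'$ satisfy
$\|q^{(j)}(\tau)\|\le\min(1,\mu+|\tau|)^{-j}$ for $0\le j\le10$. Then
\[
\|q(D)F\|_{B',t_1}\lesssim\sum_{\substack{\mu/2\le\nu\le1\\ \nu\text{ dyadic}}}
\nu\int_\R\la\nu(t-t_1)\ra^{-10}\|F\|_{B,t}\,dt .
\]
If $q$ is supported in $[-1,1]$, the same bound holds for $\|q(D)F(t_1)\|_{B'}$.
\end{lemma}

\begin{proof}
Split $q$ smoothly into pieces supported where $\min(1,\mu+|\tau|)\sim\nu$. The
kernel of a compactly supported piece is $O(\nu\la\nu t\ra^{-10})$. The
remaining piece and its first ten derivatives are bounded multipliers on
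$L^2_t$. Commuting ten times with $t$ shows that its norm between unit intervals
at distance $d$ is $O(\la d\ra^{-10})$.
\end{proof}

\section{Linear theory}

In this section Assumption~\ref{ass} is in force and $\omega$ is close to $1$.
For $\tau\ge-3\omega/2$ with $\tau\neq0$, let
\[
R(\tau):=\diag\bigl((-\Delta-\tau-i0)^{-1},\,(-\Delta+\tau+2\omega)^{-1}\bigr).
\]
We use the classical weighted resolvent bounds \cite{Ag,JK}. For $|\tau|$
bounded below, $R(\tau)$ and its first ten derivatives are uniformly bounded
from $Y$ to $X$. The operator $R(\tau)V$ is compact on $X$, and its norm is
$O(\tau^{-1/2})$ as $\tau\to\infty$.

The first entry of $R(\tau)$ has kernel
$\frac1{2\pi}K_0(\sqrt{-\tau}\,|x-y|)$. Expanding $K_0$ at the origin gives, for
small $\tau$,
\begin{equation}\label{expand}
R(\tau)W=R^\flat(\tau)W+\frac{\ell(\tau)}{2\pi}\Bigl(\int W_1\,dx\Bigr)e,
\qquad \ell(\tau):=\log\frac{c_0}{\sqrt{-\tau}} .
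\end{equation}
Here $c_0>0$ is an absolute constant, the first entry of $R^\flat(0)$ is
convolution with $-\frac1{2\pi}\log|x|$, and
$\|\partial_\tau^j(R^\flat(\tau)-R^\flat(0))\|_{Y\to X}\lesssim|\tau|^{1/2-j}$
for $j\le10$. We set $\B(\tau):=I-R^\flat(\tau)V$.

\begin{lemma}[The threshold solution]\label{thr}
The operator $\B(0)$ is invertible on $X$. The function $\psi:=\B(0)^{-1}e$ is
real, depends smoothly on $\omega$, solves $\A(0)\psi=0$, and obeys
\[
\psi=(1-\alpha(\omega)\log r)e+O(e^{-r/2})\quad(r\ge1),\qquad
\alpha(\omega):=\frac1{2\pi}\int(V\psi)_1\,dx .
\]
Moreover, $\alpha(1)=0$ and $\alpha'(1)<0$.
\end{lemma}

\begin{proof}
Let $\omega=1$. An element $\Phi$ of the kernel solves $\A(0)\Phi=0$ and equals
$(c\log r)e+O(e^{-r/2})$ at infinity. Its Wronskian
$r(\psi\cdot\Phi'-\psi'\cdot\Phi)$ with the function in (A3) is constant and
vanishes at the origin. Hence $c=0$, and $\Phi=0$ by (A2). Invertibility follows
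from the Fredholm alternative, and it persists for nearby $\omega$.

The function in (A3) solves $\B(0)\psi=e$, so $\alpha(1)=0$. Differentiating
$\A(0)\psi=0$ in $\omega$ and pairing with $\psi$ gives
$2\pi\alpha'(1)=\int(\partial_\omega V)\psi\cdot\psi-2\int\psi_2^2<0$.
\end{proof}

We extend the definition of $\N$ to nearby $\omega$ using this $\psi$. Next, let
\[
\mathcal IW(r):=\int_0^r\log(r/s)W(s)\,s\,ds .
\]
Then $\Delta\mathcal IW=W$ and $|\mathcal IW(r)|\lesssim r\|W\|_{L^2(|x|<r)}$.

\begin{lemma}\label{stat}
Suppose that $\Phi\in X$ and $\A(0)\Phi=W$. Then there is $a\in\mathbb C$ such
that $\Phi=a\psi-(\mathcal IW_1)e+\Theta$, where
\[
\|\Theta\|_X+\sup_r\frac{|\Theta_1(r)|}{\log(2+r)}\lesssim\|\sigma W\|_2 .
\]
In particular, $\|\Phi-a\psi\|_{X'}\lesssim\|\sigma W\|_2$.
\end{lemma}

\begin{proof}
Let $\Phi^\flat:=(-\mathcal IW_1,(-\Delta+2\omega)^{-1}W_2)$. The function
$\Phi-\Phi^\flat-R^\flat(0)V\Phi$ is radial, grows at most polynomially, and
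solves the free homogeneous system. It therefore equals $ae$ for some $a$. Thus
$\Phi=a\psi+\Phi^\flat+\B(0)^{-1}R^\flat(0)V\Phi^\flat$. The first component of
the last term is the logarithmic potential of an exponentially decaying
function.
\end{proof}

For $\omega<1$ we define
\begin{equation}\label{kappa}
\kappa(\omega):=c_0e^{-1/\alpha(\omega)},\qquad\text{so that}\qquad
\partial_\omega\log\kappa\sim-\alpha^{-2}.
\end{equation}
Let $\Pi$ be the projection onto
$\{\Phi;\ \int(\Phi_1+\Phi_2)Q_\omega=\int(\Phi_1-\Phi_2)\Lambda=0\}$ along the
span of $(Q_\omega,-Q_\omega)$ and $(\Lambda,\Lambda)$. We set
\[
\T(\tau):=\Pi(I-R(\tau)V)^{-1}R(\tau).
\]

\begin{lemma}[Resolvent bounds]\label{res}
Let $\omega<1$. If $\tau\ge-3\omega/2$, $\tau\ne0$, and
$\tau\notin(-2\kappa^2,-\kappa^2/2)$, then for $j\le10$
\[
\|\partial_\tau^j\T(\tau)\|_{Y\to X}\lesssim
\bigl(\alpha^{-1}+\log(2+|\tau|^{-1})\bigr)^C\min(1,|\tau|)^{-j}.
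\]
Moreover, there are $\tau_0\in(-2\kappa^2,-\kappa^2/2)$ and a real, nonzero,
exponentially decaying solution of $\A(\tau_0)\xi=0$ with
\begin{equation}\label{mode}
\|\xi\|_X+\|\nabla\xi\|_2+\|\xi_2\|_2\lesssim\alpha^{-1}\kappa\|\xi_1\|_2 .
\end{equation}
Finally, for $r\ge1$,
\begin{equation}\label{Gamma}
\T(\omega)\N=\Gamma(\omega)H_0(\sqrt\omega r)e+O(e^{-r/2}),\qquad
|\Gamma(\omega)|\sim1 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\omega=1$, $\tau\ne0,-1$, and $\Phi=R(\tau)V\Phi$. If $\tau<0$,
then $\Phi\in L^2$. If $\tau>0$, then $\Im\int R(\tau)V\Phi\cdot V\bar\Phi=0$,
so the coefficient of $H_0$ in $\Phi_1$ vanishes and again $\Phi\in L^2$. By
(A2), $I-R(\tau)V$ is invertible. At $\tau=-\omega$ the inverse has a pole. Its
range is the generalized kernel, which is two-dimensional because
$\la\Lambda,Q_\omega\ra\ne0$, and which $\Pi$ removes. By compactness and
continuity in $\omega$, this proves the first claim when $|\tau|$ is bounded
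below.

For small $\tau$, the operator $I-R(\tau)V$ is a rank one perturbation of the
invertible operator $\B(\tau)$, by \eqref{expand}. Its inverse is given by the
usual formula, with denominator
\[
d(\tau):=1-\frac{\ell(\tau)}{2\pi}\int(V\B(\tau)^{-1}e)_1\,dx
=\alpha\log\frac{\sqrt{-\tau}}\kappa+O(|\tau|^{1/3}).
\]
If $|\tau|\ge\kappa$, then $|d(\tau)|\ge1/4$. If $|\tau|\le\kappa$ and
$\tau\notin(-2\kappa^2,-\kappa^2/2)$, then $|d(\tau)|\gtrsim\alpha$.
Differentiating the formula completes the proof of the first claim.

For $\tau<0$ the function $d$ is real, and it changes sign on
$(-2\kappa^2,-\kappa^2/2)$. Let $\tau_0$ be a zero, and let
$\xi:=\B(\tau_0)^{-1}e$. Then $\xi=R(\tau_0)V\xi$, and the left-hand side of
\eqref{mode} is $O(1)$. As $\int(V\xi)_1=2\pi/\ell(\tau_0)\sim\alpha$,
Plancherel's theorem gives $\|\xi_1\|_2\gtrsim\alpha/\kappa$.

The expansion \eqref{Gamma} holds with a continuous function $\Gamma$, and
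$\Gamma(1)\ne0$ by (A4).
\end{proof}

\begin{lemma}[Stability of the assumption]\label{open}
Suppose that $g$ satisfies Assumption~\ref{ass}, and that
$(\tilde g-g)/s^{100}$ is small enough in $C^4([0,2\|Q\|_\infty^2])$. Then
$\tilde g/\tilde\omega$ satisfies Assumption~\ref{ass} for some $\tilde\omega$
close to $1$.
\end{lemma}

\begin{proof}
The implicit function theorem continues the branch $Q_\omega$, and (A1)
persists. The new function $\alpha$ is $C^1$-close to the old one, so it has a
zero $\tilde\omega$ with negative derivative. This is (A3) at frequency
$\tilde\omega$. Condition (A4) follows from the continuity of $\Gamma$.

Condition (A2) persists for $|\tau|$ bounded below, by the proof of
Lemma~\ref{res} and the symmetry $\tau\mapsto-2\omega-\tau$. For small $\tau$ it
holds because $\B(\tau)$ is invertible and, at $\tilde\omega$,
$d(\tau)=1+O(|\tau|^{1/3})$. Rescaling time and space normalizes the frequency.
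\end{proof}

\section{Long-time behaviour}

This section is devoted to Theorem~\ref{criterion}. We choose a small absolute
constant $\delta>0$, then a small $m>0$, and then a large initial time $t_0$.
Define $\omega_0<1$ by $\kappa(\omega_0)=t_0^{-1/4}$, so that
$1-\omega_0\sim1/\log t_0$. Let $\tau_0$ and $\xi$ be given by Lemma~\ref{res}
at $\omega_0$, normalized by $\|\xi_1\|_2^2=m$. The function $\xi_1+\xi_2$
satisfies \eqref{orth}. We take $\mathcal O$ to be a neighbourhood of
$Q_{\omega_0}+\xi_1+\xi_2$ in $\Sigma^2$ so small that $u(t_0)\in\mathcal O$
implies
\begin{equation}\label{data}
|\omega(t_0)-\omega_0|+\|\eps(t_0)-\xi_1-\xi_2\|_{\Sigma^2}<t_0^{-1}.
\end{equation}
Such solutions are global, remain in $H^2$, and obey Lemma~\ref{mod}.

\subsection{The bootstrap}
Fix $T\ge t_0$. In order to use multipliers in time, we extend
$(\omega,\gamma,\eps)$ from $[t_0,T]$ to the whole line, keeping $\gamma$
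continuous. For $t<t_0$ we set $\omega=\dot\gamma=\omega_0$ and
\[
\eps=e^{-i(\omega_0+\tau_0)(t-t_0)}\xi_1+e^{i(\omega_0+\tau_0)(t-t_0)}\xi_2 .
\]
For $t>T$ we set $\omega=\dot\gamma=\omega(T)$ and continue $\eps$ by the
linearized flow. Then \eqref{orth} and \eqref{eps eq} hold for all $t\ne t_0$,
with $G=0$ outside $[t_0,T]$. Conservation of the linearized energy shows that
$\eps$ is bounded in $H^1$ on $\R$.

We remove the jump at $t_0$ by subtracting a free wave:
\begin{gather*}
v^\fr:=1_{t\ge t_0}e^{i(t-t_0)\Delta}
\bigl[e^{i\gamma(t_0)}(\eps(t_0)-\xi_1-\xi_2)\bigr],\\
v:=e^{i\gamma}\eps-v^\fr,\qquad\Psi:=(v,e^{2i\gamma}\bar v).
\end{gather*}
We define $\Psi^\fr$ from $v^\fr$ in the same way, and we put
$F:=-(i\partial_t+\Delta)v$.

Let $h(t):=t^{-1/4}$ on $[t_0,T]$, extended by constants to $\R$, and let
$L:=\log(1/h)$. By \eqref{disp} and \eqref{data}, $\|v^\fr\|_X\lesssim h^4$.
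Since $\|\sigma v_t\|_2\lesssim\|v\|_X+h^4$, differentiating $\|v\|_{X^1}^2$
gives
\begin{equation}\label{point}
\|v(t)\|_{X^1}\lesssim\|v\|_{X,t}+h^4 .
\end{equation}

Our bootstrap hypotheses, for $s,t\in[t_0,T]$, are
\begin{align}
&\|\Psi\|_{X,t}\le h(t)^{1-\delta},\label{B1}\\
&h(t)^{1+\delta}\le\kappa(\omega(t))\le h(t)^{1-\delta/2},\label{B2}\\
&|\omega(t)-\omega(s)|\le h(s)^{2-4\delta}\bigl(1+h(s)^2(t-s)\bigr)
\quad\text{if }0\le t-s\le h(s)^{-3}.\label{B3}
\end{align}
They hold when $T=t_0$, and \eqref{B1} also holds for $t<t_0$, by \eqref{mode}.
We will improve each of them by a factor that tends to zero as $t_0\to\infty$.
By continuity, they then hold for all $T$. Note that \eqref{B2} gives
$\alpha\sim1/L$ and $|\omega(t)-\omega_0|\lesssim1/\log t_0$.

We write $A\lessapprox A'$ if $A\lesssim h^{-C\delta}A'$ for an absolute
constant $C$; this absorbs powers of $L$. The symbol $O_B(A)$ denotes a function
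whose norm $\|\cdot\|_{B,t_1}$ is $\lessapprox A$. For functions of compact
support in $\tau$, such bounds will also hold pointwise in time, by
Lemma~\ref{mult}. We choose $\delta$ so small that all losses are below
$h^{-1/100}$.

\subsection{Local size of the solution}
Fix $t_1\in\R$ and let $\omega_1:=\omega(t_1)$. Unless an argument is shown, $h$,
$L$, $\kappa$, $\A$, $V$, $\Pi$, $\T$, and $\psi$ are evaluated at $t_1$ or at
$\omega_1$. By \eqref{eps eq},
\begin{equation}\label{frozen}
\A(D)\Psi=S:=e^{i\gamma}(G,\bar G)+S',\qquad F=(V\Psi+S)_1,
\end{equation}
where
\[
S':=(V_{\omega(t)}-V)\Psi+V_{\omega(t)}\Psi^\fr
-\bigl(0,\,2(\dot\gamma-\omega_1)\Psi_2\bigr).
\]
The last term is not localized. This is the reason for the weak weight on the
second component of $Y$.

Suppose for the moment that \eqref{B1} holds at all times. For
$|t-t_1|\le h^{-4}/2$ we have $h(t)\sim h$. In this range Lemma~\ref{mod},
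\eqref{orth}, \eqref{point}, and \eqref{B3} give
\begin{equation}\label{source}
\begin{gathered}
|\omega(t)-\omega_1|+|\dot\gamma(t)-\omega_1|\lessapprox h^2\la h^2(t-t_1)\ra,
\qquad\|G\|_{Y,t}\lessapprox h^2,\\
\|S'\|_{Y,t}+\|(1-\Pi)\Psi\|_{X,t}\lessapprox h^3\la h^2(t-t_1)\ra .
\end{gathered}
\end{equation}
These quantities are $O(1)$ for all $t$. We will only use Lemma~\ref{mult} with
$\mu\ge h^3$. The times $|t-t_1|>h^{-4}/2$ then contribute $O(h^9)$, and we
ignore them from now on. By \eqref{kappa} and \eqref{source},
$\kappa(\omega(t))=(1+o(1))\kappa$ for $|t-t_1|\le h^{-3}$.

Call a smooth scalar symbol $q$ \emph{admissible} if it vanishes on
\[
(-\infty,-3\omega_1/2]\cup[-2\kappa^2,-\kappa^2/2]\cup[-h^3,h^3]
\]
and $|q^{(j)}(\tau)|\lesssim\min(1,|\tau|)^{-j}$ for $j\le10$. We claim that, for
such $q$,
\begin{equation}\label{rep}
q(D)\Psi=[q\T](D)S+q(D)(1-\Pi)\Psi .
\end{equation}
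Indeed, $v$ is the sum of the exact mode, whose frequencies are negative, and a
function that vanishes for $t<t_0$. Applying Duhamel's formula to the latter, we
obtain
\begin{equation}\label{outgoing}
q(D)v=\bigl[q(\tau)(-\Delta-\tau-i0)^{-1}\bigr](D)F
\end{equation}
for any symbol that obeys the derivative bounds and vanishes near $\tau=0$. The
second equation in \eqref{frozen} is elliptic on the support of an admissible
$q$. Hence $[q(I-RV)](D)\Psi=[qR](D)S$, and \eqref{rep} follows by composing
with $\Pi(I-RV)^{-1}=\Pi+\T V$.

Fix a smooth real function $\chi_+$ that vanishes for $\tau\le-3\omega_1/2$ and
satisfies $\chi_+(\tau)+\chi_+(-2\omega_1-\tau)=1$. Let
$\gamma_1(t):=\gamma(t_1)+\omega_1(t-t_1)$. By \eqref{source},
$|\gamma-\gamma_1|\lessapprox h^2\la t-t_1\ra^2$.

\begin{lemma}[Local size]\label{size}
For every $t_1\in\R$ we have:
\begin{itemize}
\item[(a)] $q(D)\Psi=O_X(h^2)$ for every admissible $q$.
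\item[(b)] $\|P_\mu\Psi(t_1)\|_X\lesssim L\sqrt\mu$ for $h^3\le\mu\le h$.
\item[(c)] $v=(\chi_+(D)\Psi)_1+e^{2i\gamma}\overline{(\chi_+(D)\Psi)_2}
+O_X(h^3)$.
\item[(d)] $\|\Psi\|_{X,t_1}\lesssim L\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
We first take $t_1\ge T$. On $t>T$ we then have $\gamma=\gamma_1$, while $S$ and
$(1-\Pi)\Psi$ involve only $\Psi^\fr$. So the argument below uses \eqref{B1}
only for $t\le T$. Part (d) then extends \eqref{B1} to all times, after which
the argument applies to every $t_1$.

Part (a) follows from \eqref{rep}, \eqref{source}, and Lemmas~\ref{mult}
and~\ref{res}.

For (b), let $\Phi:=P_\mu\Psi(t_1)$. Since $\Psi$ is bounded in $L^2$, we have
$\|\Phi\|_2\lesssim1$ and $\|DP_\mu\Psi(t_1)\|_2\lesssim\mu$. By \eqref{frozen},
\[
\A(0)\Phi=\diag(1,-1)DP_\mu\Psi(t_1)+P_\mu S(t_1),
\]
and the last term is $\lessapprox h^2$ in $Y$. Lemma~\ref{stat} now gives
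\[
\|\Phi-a\psi\|_X\lesssim\sqrt\mu,\qquad
|\Phi_1-a\psi_1|\lesssim\mu\la r\ra+h^{2-C\delta}\log(2+r).
\]
Take the $L^2$-norm of the second inequality over
$\mu^{-1/2}\le r\le2\mu^{-1/2}$. The norm of $\psi_1$ there is
$\gtrsim\alpha\mu^{-1/2}$, and the norms of $\Phi_1$ and of the right-hand side
are $O(1)$. Thus $|a|\lesssim L\sqrt\mu$, which proves (b).

The symmetry of $\chi_+$ gives the identity
\[
(1-\chi_+(D))v=e^{2i\gamma_1}\,\overline{\chi_+(D)(e^{2i\gamma_1}\bar v)} .
\]
Replacing $\gamma_1$ by $\gamma$ costs $O_X(h^3)$, which proves (c). Finally,
$\chi_+-P_{4\kappa^2}$ is admissible, so (d) follows from (a), (b), and (c).
\end{proof}

In view of \eqref{B2}, part (d) improves \eqref{B1}.

\subsection{The second harmonic}
Let $P:=P_{1/8}$. For $\mu\sim h^{2+3\delta}$, let $P^\flat_\mu$ be the symbol
that equals $P_\mu$ for $\tau\le0$ and $P$ for $\tau\ge0$. By \eqref{B2},
$\mu\ll\kappa^2$. The following error size accounts for the cutoff of $G$ at
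$t_0$ and at $T$:
\[
\E(t):=h(t)^3+h(t)^2\bigl(\la t-t_0\ra^{-1}+\la t-T\ra^{-1}\bigr).
\]

\begin{lemma}[Fine structure]\label{fine}
Let $t_1\in\R$, and let $q$ be $P$ or $P^\flat_\mu$. There is $a_q\in\mathbb C$
such that, at time $t_1$,
\begin{equation}\label{fine1}
\|\partial_tq(D)\Psi\|_X+\|q(D)S\|_Y+\|q(D)\Psi-a_q\psi\|_{X'}\lessapprox\E .
\end{equation}
The amplitude $a(t_1):=a_P$ obeys $|a|\lesssim L\kappa$. Moreover, on any
annulus $r\sim L^2$ and for times in $[t_0,T]$,
\begin{equation}\label{fine2}
u=Pv+b+O_{H^2}(\E),\qquad b:=\Gamma(\omega)a^2e^{-i\gamma}H_0(\sqrt\omega r).
\end{equation}
\end{lemma}

\begin{proof}
Write $\tau P=\tau P_{4\kappa^2}+\tau(P-P_{4\kappa^2})$. The first term
contributes $O_X(h^3)$ to $\partial_tP\Psi$. The second is admissible, so
$\partial_tP\Psi=O_X(h^2)$. Likewise, $\chi_+(D)\Psi=P\Psi+O_X(h^2)$. Let
\[
\Phi:=P\Psi(t_1),\qquad
\eps_1:=e^{-i\gamma_1}\Phi_1+e^{i\gamma_1}\bar\Phi_2 .
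\]
Using these bounds and Lemma~\ref{size}(c) at all times near $t_1$, we find
$\|\eps-\eps_1\|_{X,t}\lessapprox h^2\la t-t_1\ra^2$. By Lemma~\ref{mod},
\begin{equation}\label{quad}
e^{i\gamma}(G,\bar G)=1_{[t_0,T]}\,e^{i\gamma_1}
\bigl(G_2(\eps_1,\eps_1),\overline{G_2(\eps_1,\eps_1)}\bigr)+\text{error},
\end{equation}
where the norm $\|\cdot\|_{Y,t}$ of the error is
$\lessapprox h^3\la t-t_1\ra^2$.

Without the cutoff, the main term in \eqref{quad} is a trigonometric polynomial
with frequencies $\omega_1$, $-\omega_1$, and $-3\omega_1$. It is annihilated by
$P_{1/4}$. Therefore $P_{1/4}[e^{i\gamma}(G,\bar G)](t_1)$ is
$\lessapprox\E(t_1)$ in $Y$. This function does not depend on the time at which
the coefficients were frozen, so the bound holds at every time.

Now let $q'$ be a symbol supported in $|\tau|\le1/4$ that satisfies the
hypothesis of Lemma~\ref{mult} with $\mu\gtrsim h^{2+3\delta}$. As
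$q'=q'P_{1/4}$, the previous bound and \eqref{source} show that $q'(D)S$ is
$\lessapprox\E$. If $q'$ is also admissible, then $q'(D)\Psi=O_X(\E)$ by
\eqref{rep}. We apply this to $\tau(P-P_{4\kappa^2})$ and to
$\tau(P^\flat_\mu-P_\mu)$. The remaining symbols $\tau P_{4\kappa^2}$ and
$\tau P_\mu$ contribute $O_X(h^3)$. This bounds the first two terms in
\eqref{fine1}, and Lemma~\ref{stat} then bounds the third. The estimate on $a$
follows from Lemma~\ref{size}.

To prove \eqref{fine2}, replace $\Phi$ by $a\psi$ in \eqref{quad} and apply
\eqref{rep} with the admissible symbol $\chi_+-P$. This symbol equals $1$ at
$\omega_1$ and vanishes at $-3\omega_1$. The operator $\T(\omega_1)$ annihilates
$(Q_{\omega_1},Q_{\omega_1})$ and $(\Lambda,-\Lambda)$. Thus
\[
(\chi_+-P)(D)\Psi=a^2e^{-i\gamma_1}\T(\omega_1)\N+|a|^2e^{i\gamma_1}\phi_0+O_X(\E),
\]
where $\phi_0$ decays exponentially. We insert this in Lemma~\ref{size}(c) and
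use \eqref{Gamma}. On the annulus, $Q_\omega$, $\phi_0$, and the second
components of $\psi$ and $\T(\omega_1)\N$ are $O(h^{10})$. Finally, on
$[t_1-1,t_1]$ we may replace $a(t_1),\gamma_1,\omega_1$ by
$a(t),\gamma(t),\omega(t)$, by \eqref{source} and \eqref{fine1}.
\end{proof}

\subsection{The energy flux}

\begin{lemma}[Drift of the frequency]\label{drift}
Let $t_0\le s\le t\le T$ with $t-s\le h^{-3}$, where $h=h(s)$. Then
\[
E(Q_{\omega(s)})-E(Q_{\omega(t)})=4\int_s^t\omega|\Gamma(\omega)|^2|a|^4\,dt'
+O\bigl(h^{2-3\delta}+h^{5-C\delta}(t-s)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\varphi(r):=\chi(r/L^2)$, and let $E_\varphi$ be the energy with the weight
$\varphi$ inserted in its density. The term of $E_\varphi(Q_\omega+\eps)$ that
is linear in $\eps$ is negligible, by \eqref{orth}. Hence
$E_\varphi(u)=E(Q_\omega)+O(h^{2-3\delta})$. The local conservation law is
\[
\frac d{dt}E_\varphi(u)=-\Re\int\varphi'\,\partial_ru\,\bar u_t\,dx .
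\]
Put $w:=Pv$ and split $\partial_ru=\partial_r(u-w)+\partial_rw$. All the
estimates below are on the support of $\varphi'$.

By \eqref{fine1}, $\Delta w=O_{L^2}(\E)$. So \eqref{fine2} and the equation give
$u_t=-i\omega b+O_{L^2}(\E)$. Since $r\Im(\bar H_0\partial_rH_0)=2/\pi$, the
contribution of $\partial_r(u-w)$ is
\[
\omega\int\varphi'\Im(\bar b\,\partial_rb)\,dx=-4\omega|\Gamma|^2|a|^4,
\]
up to an error whose integral over a unit time interval is $\lessapprox h^2\E$.

For the other contribution, let $\beta(r):=\psi_1'/\psi_1$, evaluated at
$\omega(s)$. This function is real and bounded, as $\psi_1=1+o(1)$ on the
annulus. On $[s,t]$ the frequency changes by $\lessapprox h$, so
$\partial_rw-\beta w=O_{L^2}(h^2)$ by \eqref{fine1}. We write
\begin{align*}
\Re(\partial_rw\,\bar u_t)
&=\partial_t\Bigl[\Re\bigl(\partial_rw\,\overline{(u-w)}\bigr)
+\tfrac12\beta|w|^2\Bigr]\\
&\quad-\Re\bigl(\partial_rw_t\,\overline{(u-w)}\bigr)
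+\Re\bigl((\partial_rw-\beta w)\bar w_t\bigr).
\end{align*}
The first line yields boundary terms of size $O(L^C\kappa^2)=O(h^{2-3\delta})$.
The second is again an error of size $h^2\E$. Integrating in time completes the
proof.
\end{proof}

By \eqref{dE} and the bound $|a|\lesssim L\kappa$, this lemma improves
\eqref{B3}.

\subsection{The mass of the cloud}
Fix a smooth function $\chi_0$ that is supported in $[-4,-1/4]$ and equals one
on $[-2,-1/2]$. Let $P^\kappa:=\chi_0(D/\kappa^2)$.

\begin{lemma}[The cloud is not released]\label{mass}
At every time $t_1\in[t_0,T]$,
\[
\|v\|_2^2=m+O(1/\log t_0)\qquad\text{and}\qquad
\|v-P^\kappa v\|_2^2\lesssim1/\log t_0 .
\]
\end{lemma}

\begin{proof}
By \eqref{orth} and \eqref{radial},
\[
\|u\|_2^2=\|Q_\omega\|_2^2+\|\eps\|_2^2,\qquad
E(u)=E(Q_\omega)+\tfrac12\|\nabla\eps\|_2^2+O(\|\eps\|_{X^1}^2).
\]
Recall that $|\omega-\omega_0|\lesssim1/\log t_0$. The conservation laws,
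\eqref{mode}, and \eqref{data} therefore give the first claim, and also
$\|\nabla v(t_1)\|_2^2\lesssim1/\log t_0$. For the second claim we write
\[
1-P^\kappa=(1-P)+(P-P^\flat_\mu-P^\kappa)+P^\flat_\mu .
\]

\emph{High frequencies.} The quantity $\|\nabla v\|_2^2$ changes by
$\lessapprox h^2$ per unit time. The symbol $(1-P)/\tau$ has a bounded, rapidly
decaying kernel, and $\|v_t\|_{H^{-1}}\le\|\nabla v\|_2+\|F\|_2$. Hence
$(1-P)v(t_1)$ is $O((\log t_0)^{-1/2})$ in $H^{-1}$ and in $\dot H^1$, and so
also in $L^2$.

\emph{Negative frequencies.} For $-1\le\tau<0$ we have
\begin{equation}\label{neg}
\|\partial_\tau^j(-\Delta-\tau)^{-1}\|_{Y\to L^2}\lesssim|\tau|^{-1/2-j}.
\end{equation}
Let $q$ be admissible and supported in $[-1/4,-\mu/4]$. Combining
\eqref{outgoing}, \eqref{frozen}, and \eqref{rep}, we express $q(D)v$ as
multipliers applied to $S$ and to $(1-\Pi)\Psi$. Then \eqref{source} and
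\eqref{neg} give
\begin{equation}\label{negmass}
\|q(D)v(t_1)\|_2\lessapprox\mu^{-1/2}h^2\lessapprox h .
\end{equation}
This applies in particular to $q=P-P^\flat_\mu-P^\kappa$.

\emph{Slow radiation.} Let $\Psi^\flat:=P^\flat_\mu\Psi$. The symbol
$P^\flat_\mu-P_{h^3}$ is admissible, so
$\|\Psi^\flat\|_X\lessapprox h^{3/2}$ by Lemma~\ref{size}. For fixed $\mu$,
\eqref{frozen} gives
\[
\frac d{dt}\|P^\flat_\mu v\|_2^2
=-2\Im\int(V\Psi^\flat+P^\flat_\mu S)_1\,\overline{\Psi^\flat_1}\,dx .
\]
By \eqref{fine1}, $\Psi^\flat$ is a multiple of the real function $\psi$ up to
an error $\lessapprox\E$, and $P^\flat_\mu S$ is $\lessapprox\E$. The right-hand
side is therefore $\lessapprox h^{3/2}\E$.

Divide $[0,T]$ at the points $2^kt_0$, $k\ge0$, and keep $\mu$ fixed on each
piece. On one piece, $\|P^\flat_\mu v\|_2^2$ changes by $\lessapprox h^{1/2}$.
Changing $\mu$ between consecutive pieces costs $\lessapprox h$, by
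\eqref{negmass}. At time $0$ we have
$\|P^\flat_\mu v\|_2\lesssim(\mu t_0)^{-9}$, because $P^\flat_\mu$ annihilates
the exact mode. Summing the geometric series, we obtain
$\|P^\flat_\mu v(t_1)\|_2^2\le t_0^{-1/10}$.
\end{proof}

\subsection{Conclusion of the argument}
By \eqref{outgoing},
\begin{equation}\label{cloudrep}
P^\kappa v=\bigl[\chi_0(\tau/\kappa^2)(-\Delta-\tau)^{-1}\bigr](D)\,PF,
\end{equation}
and $\|PF(t)\|_Y\lesssim|a(t)|+h^{2-C\delta}$ by \eqref{frozen} and
\eqref{fine1}. Together with \eqref{neg} and Lemma~\ref{mass}, this yields
\[
\sqrt m\lesssim\kappa\int\la\kappa^2(t-t_1)\ra^{-10}|a(t)|\,dt .
\]
Let $I\subset[t_0,T]$ be an interval of length $h^{-3}$, with $h$ evaluated at
its left endpoint. We average the last inequality over $t_1$ in the middle half
of $I$ and use H\"older's inequality. Since also $|a|\lesssim L\kappa$, we get
\[
m^2\kappa^4|I|\lesssim\int_I|a|^4\,dt\lesssim L^4\kappa^4|I| .
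\]
The errors in Lemma~\ref{drift} are much smaller than the left-hand side. So the
increment of $\omega$ over $I$ obeys the same two bounds. By \eqref{kappa}, the
increment of $\kappa^{-4}$ lies between $cm^2L^2|I|\ge|I|$ and $CL^6|I|$. On any
shorter interval, $\kappa$ changes by a factor $1+o(1)$. Summing over
consecutive intervals, we obtain
\begin{equation}\label{law}
t/2\le\kappa(\omega(t))^{-4}\lesssim t\log^6t .
\end{equation}
This improves \eqref{B2} and closes the bootstrap.

By \eqref{law}, $\omega(t)\to1$. By Lemma~\ref{size}(d) and \eqref{point},
$\eps(t)\to0$ in $X^1$. With \eqref{radial}, this proves \eqref{local}.

For $\tau\sim-\kappa^2$, the operators
$\kappa^{2j}\partial_\tau^j(-\Delta-\tau)^{-1}$ map $Y$ to
$\la\kappa x\ra^{-1}L^2$ with norm $O(\kappa^{-1})$, and to $L^\infty$ with norm
$O(L)$. Thus \eqref{cloudrep} gives
\[
\|\la\kappa x\ra P^\kappa v\|_2\lesssim L,\qquad
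\|P^\kappa v\|_\infty\lesssim L^2\kappa .
\]
By \eqref{law}, the mass of $P^\kappa v$ outside
$(\log t)^{-3}\le rt^{-1/4}\le(\log t)^3$ tends to zero. Lemma~\ref{mass} now
gives \eqref{cloud}, once the initial time is translated to zero. This completes
the proof of Theorem~\ref{criterion}.

\section{Construction of the nonlinearity}

We turn to Theorem~\ref{example}. In this section $\omega=1$, and inner products
and norms are taken with respect to $r\,dr$.

We prescribe the soliton rather than the nonlinearity. Let $Q$ be a smooth
positive radial function that is a multiple of $K_0(r)$ for large $r$, and
suppose that $Z:=-Q'/r$ is positive. The formula $g(Q^2)=1-\Delta Q/Q$ defines a
smooth function on $[0,Q(0)^2]$ that vanishes near zero. We extend it to an
element of $C_c^\infty((0,\infty))$. Then $Q$ is a soliton profile, and
\begin{equation}\label{ident}
L_-Q=0,\qquad L_+Z=\zeta Z,\qquad\text{where }\zeta:=\frac{2Z'}{rZ}.
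\end{equation}
We first find a profile with no internal modes or resonances. We then create a
resonance by perturbing its tail.

\subsection{A stiff profile}
Fix $r_0\ge10$ so large that $\beta:=K_2(r_0)/K_1(r_0)\le6/5$. Let $Q=K_0$ for
$r\ge r_0$, so that $Z'/Z=-\beta$ at $r_0$. For $r\le r_0$ we determine $Q$ by
choosing a smooth $\zeta$ with
\[
\zeta=2A\ \text{ on }[0,r_0-\varepsilon],\qquad
-1\le\zeta\le2A\ \text{ on }[r_0-\varepsilon,r_0].
\]
Here $A$ is large, and $\varepsilon$ is small depending on $A$. On $[0,r_0]$ we
have $Z\le2Z(r_0)$, so $Q\sim1$ there, uniformly in $A$. We call this profile
$Q^0$.

\begin{lemma}\label{stiff}
The profile $Q^0$ satisfies \textup{(A1)}. In addition:
\begin{itemize}
\item[(a)] For $0<\lambda\le1$, the system \eqref{pm} has no nonzero bounded
solution.
\item[(b)] For $\lambda>0$, no solution of \eqref{pm} that is regular at the
origin satisfies $\phi_+>0>\phi_-$ and $\phi_\pm'/\phi_\pm\le-1.3$ at $r=r_0$.
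\end{itemize}
\end{lemma}

\begin{proof}
The subscripts `in' and `out' refer to $r<r_0$ and $r>r_0$. By \eqref{ident},
\begin{align*}
\la L_+\phi,\phi\ra&=\|Z(\phi/Z)'\|_\inn^2+\la\zeta\phi,\phi\ra_\inn
+\|\phi'\|_\out^2+\|\phi\|_\out^2-\beta r_0\phi(r_0)^2,\\
\la L_-\phi,\phi\ra&=\|Q(\phi/Q)'\|_\inn^2
+\|\phi'\|_\out^2+\|\phi\|_\out^2-\beta'r_0\phi(r_0)^2,
\end{align*}
where $\beta':=K_1(r_0)/K_0(r_0)<\beta$. Since $(rK_1)'=-rK_0$,
\[
r_0K_1(r_0)\phi(r_0)=\la\phi,Q\ra_\out-\la\phi',K_1\ra_\out .
\]
The function $\sqrt re^rK_1(r)$ is decreasing, so
$\|K_1\|_\out^2\le r_0K_1(r_0)^2/2$. Therefore
\begin{equation}\label{trace}
\beta r_0\phi(r_0)^2\le\tfrac23\|\phi'\|_\out^2+C\la\phi,Q\ra_\out^2 .
\end{equation}

If $\phi_+\perp Q$, then $|\la\phi_+,Q\ra_\out|\lesssim\|\phi_+\|_\inn$. The
integral of $\phi_+^2$ over $[r_0-\varepsilon,r_0]$ is
$O(\varepsilon)(\phi_+(r_0)^2+\|Z(\phi_+/Z)'\|_\inn^2)$. For large $A$ and small
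$\varepsilon$ we deduce that
\[
\la L_+\phi_+,\phi_+\ra\ge\|\phi_+\|_\out^2+A\|\phi_+\|_\inn^2,
\]
which proves (A1). If $\la\phi_-,Q\ra_\out=0$, then \eqref{trace} and
Poincar\'e's inequality give
\[
\la L_-\phi_-,\phi_-\ra\ge\|\phi_-\|_\out^2+c\|\phi_-\|_\inn^2,
\]
with $c>0$ independent of $A$. Take $A\ge2/c$. For $0\le\lambda\le1$ and
$\phi_+\perp Q$ we obtain
\begin{equation}\label{form}
\la L_+\phi_+,\phi_+\ra+\la L_-\phi_-,\phi_-\ra-2\lambda\la\phi_+,\phi_-\ra
\ge\tfrac A2\|\phi_+\|_\inn^2 .
\end{equation}
No condition on $\phi_-$ is needed here, since the left-hand side does not
change when a multiple of $Q$ is added to $\phi_-$.

Now consider a bounded solution as in (a). It has $\phi_+\perp Q$. Multiply it
by cutoffs that tend to $1$ and whose gradients tend to zero in $L^2(\R^2)$, and
restore the orthogonality with a vanishing multiple of a fixed bump. The
left-hand side of \eqref{form} then tends to zero. Hence $\phi_+=0$ for $r<r_0$,
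and the solution vanishes.

For (b) we use a monotonicity argument of the kind known in one dimension
\cite{KS,CGP}. Let $y:=-(\phi_+/Z)'/(\phi_+/Z)$. By \eqref{ident},
\[
\bigl(rQ^2(\phi_-/Q)'\bigr)'=-\lambda rQ\phi_+,\qquad
(rZ^2y)'=rZ^2\bigl(y^2-\zeta+\lambda\phi_-/\phi_+\bigr).
\]
At $r_0$ we have $y\ge0.1$ and $(\phi_-/Q)'>0$. Move inwards for as long as
$\phi_+>0>\phi_-$. The quantity $rQ^2(\phi_-/Q)'$ increases, so $\phi_-$ stays
negative. The function $y$ cannot reach zero in $[r_0-\varepsilon,r_0]$, since
$(rZ^2y)'\le rZ^2(y^2+1)$ and $\varepsilon$ is small. It cannot reach zero
further in, where $\zeta>0$. So $\phi_+$ stays positive. Hence
$rQ^2(\phi_-/Q)'$ does not tend to zero at the origin, and the solution is not
regular.
\end{proof}

\subsection{Creating the resonance}
Let $B$ be smooth and nondecreasing, with $B=0$ on $(-\infty,0]$ and $B=1$ on
$[1,\infty)$. For large $\rho$ and $0\le\eta\le1/(\rho\log\rho)$, set
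\[
Q:=Q^0e^{\eta B(r-\rho)} .
\]
Below, $o(1)$ refers to $\rho\to\infty$, uniformly in $\eta$. The matrix $V$
changes only on the \emph{ring} $\rho\le r\le\rho+1$. There, with $s=Q^2$,
\begin{equation}\label{ring}
g(Q^2)=\eta\bigl[(2B'-B'')(r-\rho)+o(1)\bigr],\qquad
s\partial_s=\bigl(-\tfrac12+o(1)\bigr)\partial_r,
\end{equation}
where the errors are small in $C^2$. In particular, $V=O(\eta)$ on the ring and
$\int_\rho^{\rho+1}V_1\,dr=(2+o(1))\eta$. Condition (A1) persists, since $Q$ and
$L_+$ change very little.

\emph{No eigenvalues with $\lambda\ge1$.} Beyond the ring, an $L^2$ solution is
a multiple of $\Phi=(0,K_0(\mu r))$, where $\mu=\sqrt{1+\lambda}\ge\sqrt2$.
Integrate inwards by variation of parameters. Across the ring, the Cauchy data
$(\Phi,\Phi'/\mu)$ differ from the free ones by $O(\eta)K_0(\mu\rho)$, uniformly
in $\lambda$. On $[r_0,\rho]$ the system is free, and $\Phi_1$ grows at most by
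a power of $\rho$. At $r_0$, therefore,
\[
\phi_\pm=\pm(1+o(1))K_0(\mu r_0),\qquad
\phi_\pm'/\phi_\pm\le-(1-o(1))\mu .
\]
This is excluded by Lemma~\ref{stiff}(b). The argument includes $\eta=0$.

\emph{Solutions at $\tau=0$ and $\tau=1$.} The solutions that are regular at the
origin form a two-dimensional space. Those for which $\Phi_2$ decays form a
line. Indeed, two of them have zero Wronskian, so their first components are
proportional for large $r$, and a combination lies in $L^2$. For $\eta=0$,
Lemma~\ref{stiff} shows that we can normalize this solution so that, for some
$\vartheta\in\R$,
\[
\Phi_1=\log r+O(1)\quad(\tau=0),\qquad
\Phi_1=r^{-1/2}(\cos(r+\vartheta)+o(1))\quad(\tau=1).
\]
For $\eta>0$ we must add, on $r\le\rho$, a multiple of a fixed regular solution
whose second component grows like $I_0(\mu r)$. By variation of parameters
across the ring, the coefficient is $O(e^{-\rho})$ and is continuous in $\eta$.
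The formulas above remain valid on the ring, and there
$|\Phi_2|+|\Phi_2'|\lesssim\eta\sup_{\rm ring}|\Phi_1|$.

Let $\tau=0$. Integrating $(r\Phi_1')'=-r(V\Phi)_1$ across the ring gives
\[
r\Phi_1'=1-2\eta\rho\log\rho+o(1)\qquad\text{for }r\ge\rho+1 .
\]
We now let $\eta$ be the first zero of this constant. Then
$\eta=(1+o(1))/(2\rho\log\rho)$. The function $\psi:=\Phi/\Phi_1(\infty)$ tends
to $e$. It is $O(1/\log\rho)$ on $[0,r_0]$, and
\begin{equation}\label{psiring}
\psi_1=1+o(1),\qquad|\psi_2|+|\psi'|\lesssim\eta\qquad\text{on the ring}.
\end{equation}

\emph{No eigenvalues with $0<\lambda<1$.} Consider the parameters
$\eta'\in[0,\eta]$ for which there is such an eigenvalue. By the coercivity of
the linearized energy, the nonzero eigenvalues are real and bounded away from
zero. Those in $(0,1)$ are isolated, so they persist under perturbation. Our set
of parameters is therefore open.

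It is also closed in $[0,\eta)$. Otherwise some eigenvalues would tend to $1$.
The eigenfunctions, normalized on $[0,\rho+2]$, would then converge to a bounded
solution at $\tau=0$, because $zK_0'(z)/K_0(z)\to0$ as $z\to0$. This contradicts
the choice of $\eta$. By Lemma~\ref{stiff}(a) the set does not contain $0$, so it
is empty. Negative $\lambda$ are handled by symmetry, and (A2) follows.

\emph{Verification of \textup{(A3)}.} Let $\theta:=\Lambda/Q'$. From
$L_+\Lambda=-Q$ and $L_+Q'=-Q'/r^2$ we get
\[
\theta'(r)=\frac1{rQ'(r)^2}\int_r^\infty\bigl(sQ|Q'|+Q'^2\theta/s\bigr)\,ds .
\]
The operator $L_+^{-1}$ is bounded uniformly in $\rho$, so $\Lambda$ is
uniformly bounded. Also, $Q'/Q$ is close to $-1$ when $r$ and $\rho$ are large.
The ratio $|\theta|/r$ is bounded at infinity, where the equation is free. If
$M$ is its supremum over $r\ge r_1$, the formula gives $|\theta'|\le1+CM/r$.
Taking $r_1$ to be a large constant, we find $M\lesssim1$. Hence
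$\theta'\to1/2$ as $r,\rho\to\infty$, and $(r\theta)'=(1+o(1))\rho$ on the ring.

Since $V$ is a function of $Q$, we have $\partial_\omega V=\theta V'$.
Integrating by parts on the ring and using \eqref{psiring},
\begin{align*}
\int_0^\infty(\partial_\omega V)\psi\cdot\psi\,r\,dr
&=-\int_\rho^{\rho+1}\bigl[(r\theta)'V\psi\cdot\psi
+2r\theta V\psi\cdot\psi'\bigr]dr+O\bigl((\log\rho)^{-2}\bigr)\\
&=-(2+o(1))\eta\rho+O\bigl(\eta^2\rho^2+(\log\rho)^{-2}\bigr)
=-\frac{1+o(1)}{\log\rho}.
\end{align*}
This is negative, which proves (A3).

\emph{Verification of \textup{(A4)}.} Let $\Phi$ be the solution at $\tau=1$. By
Green's identity, it suffices to show that $\int\N\cdot\Phi\,r\,dr\ne0$. The
region $r\le r_0$ contributes $O(1)$. On the ring, by \eqref{ring} and
\eqref{psiring},
\[
\N_1=\frac1{2Q}\bigl[((s\partial_s)^2+s\partial_s)g+o(\eta)\bigr],\qquad
\N_2=O(\eta/Q),
\]
and $1/Q=(1+o(1))\sqrt{2r/\pi}\,e^r$. Elsewhere $\N$ vanishes. Thus, for some
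constant $c>0$,
\[
\int\N\cdot\Phi\,r\,dr
=c\,\eta\rho e^\rho\bigl[\Re\bigl(e^{i(\rho+\vartheta)}\mathcal J\bigr)+o(1)\bigr],
\]
where, with $z:=1+i$,
\[
\mathcal J:=\int e^{zx}\bigl(\tfrac14\partial_x^2-\tfrac12\partial_x\bigr)
(2B'-B'')\,dx=\tfrac14z(z+2)^2\int_0^1e^{zx}B'(x)\,dx .
\]
The last integral has positive real part, so $\mathcal J\ne0$. We choose $\rho$
large with $e^{i(\rho+\vartheta)}\mathcal J>0$. Then (A4) holds, and
Theorem~\ref{example} is proved.

\section{Combined powers}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $g$ be given by Theorem~\ref{example}. The function $g(s)/s^{100}$ is smooth,
so we can approximate it in $C^4([0,2\|Q\|_\infty^2])$ by a polynomial. Adding a
small negative multiple of a higher power makes the leading coefficient
negative. The resulting nonlinearity has the form in \eqref{nls}, with
$p_j=198+2j$ and $\lambda_J>0$.

By Lemma~\ref{open}, Assumption~\ref{ass} holds after rescaling, for this
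nonlinearity and for all those with nearby coefficients. The theorem follows
from Theorem~\ref{criterion}. The rescaling changes $m$ and the radii of the
annulus by constant factors. This is harmless, because Section~4 gives
\eqref{cloud} with the exponent $3$ in place of $4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that there is such a decomposition, and let $\varepsilon>0$. By
compactness, the sum of the $w_k$ has $L^2$-norm at most $\varepsilon$ outside a
set $\mathcal S(t)$ of bounded measure. By \eqref{radial}, the mass of $u(t)$ in
$\Omega(t)\cap\mathcal S(t)$ tends to zero. The mass of $e^{it\Delta}u_+$ in
$\Omega(t)$ also tends to zero, by density and the dispersive inequality. Hence
$\limsup_{t\to\infty}\|u(t)\|_{L^2(\Omega(t))}\le\varepsilon$. For small
$\varepsilon$ this contradicts \eqref{cloud}.
\end{proof}

\end{document}
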